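\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathsf{P}}
\newcommand{\Exp}{\mathsf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\let\be=\beta \let\si=\sigma \let\La=\Lambda \let\Ga=\Gamma
\let\ve=\varepsilon \let\de=\delta

\begin{document}

\title[Griffiths singularities in dilute Ising models]{Griffiths
singularities in temperature and field for dilute Ising ferromagnets
and spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{82B20, 82B44, 60K35, 30C85}

\keywords{Griffiths singularities, dilute spin glasses, weak boundary
bonds, zeros of partition functions.}

\begin{abstract}
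We consider the nearest-neighbour Ising model on $\Z^d$, $d\geq2$,
with couplings of random sign and with bond or site dilution below the
percolation threshold. For all concentrations outside a set of
Hausdorff dimension zero, we prove that the zero-field quenched free
energy is analytic at every temperature above the critical temperature
of the pure ferromagnet, and at no other positive temperature. This
holds for the dilute ferromagnet as well as for the dilute spin glass.
For the spin glass we also establish the Griffiths singularity in the
magnetic field, and at low temperatures we find a whole interval of
singular fields.
\end{abstract}

\maketitle

\section{Introduction}

A random magnet contains arbitrarily large regions in which it looks
like a pure ferromagnet. Griffiths \cite{Gr69} discovered that these
regions affect the thermodynamics even when the system as a whole does
not order. The free energy of a dilute Ising ferromagnet fails to be
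analytic in the magnetic field $h$ at $h=0$ once the temperature is
below the critical temperature of the undiluted model; see also
\cite{Su82}. A similar ``Griffiths phase'' is expected in spin glasses
\cite{RSP85,Br87}, and there is numerical evidence for it
\cite{MNH08}. Much of the later rigorous work has shown that
clustering and smoothness survive in the presence of such regions
\cite{FI84,DKP95}.

The proofs that a singularity is really there rest on the Lee-Yang
theorem. It confines the zeros of all partition functions to a line,
so that their contributions add up. No such theorem holds in the
temperature variable, or for couplings of both signs. To our
knowledge, two basic questions have therefore remained open, even
below the percolation threshold. Is the zero-field free energy a
singular function of the \emph{temperature} in the Griffiths phase?
And does the free energy of a \emph{spin glass} have a Griffiths
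singularity at all? (The thermal singularity found by McCoy and Wu
\cite{MW68} concerns layered disorder and the critical temperature of
the random system.)

For these questions it is not enough to find zeros near the real axis,
as an example of Wolff \cite{Wo21} shows. Take a disc tangent to the
real axis and fill it, up to a null set, by disjoint discs with
centres $z_k$ and radii $r_k$. The poles of $\sum_k r_k^2/(z-z_k)$
have positive residues and accumulate at the point of tangency.
Nevertheless, by the mean-value property, the sum is a rational
function on the real axis, analytic at every real point.

We answer both questions affirmatively for concentrations $p$ below
the percolation threshold, apart from a possible exceptional set of
values of $p$ which has Hausdorff dimension zero. The singular
temperatures are exactly those at or below the pure critical
temperature. For the field singularity of a strongly diluted spin
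glass at low temperatures, we show that there are no exceptional
values. The percolating regime is not treated.

Our starting point is the work of van Enter, Medve\v{d}, and
Neto\v{c}n\'y \cite{EMN02} on random boundary conditions, continued in
\cite{ENS05}. They showed that an ordered Ising cube with weak
boundary bonds behaves as a two-state system. The choice between the
states is made by a boundary free energy which is negligible per site
but large in total. In their setting this free energy varies
erratically with the size of the cube, and hence so does the state. We
use the same mechanism, with boundary bonds whose total effect varies
abruptly with the temperature or the field.

As in \cite{EMN02}, the mechanism is visible in a toy model with rigid
blocks. Let two blocks with spins $s,s'=\pm1$ be joined by $N$ chains
of $n$ bonds each. With $\tau=\tanh^n\be$, one has
\begin{equation}
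 Z\propto(1+\tau)^N+(1-\tau)^N,\qquad
 \av{ss'}=\tanh\bigl(N\tanh^{-1}\tau\bigr).
\end{equation}
If $N\approx(\tanh\be_0)^{-n}$, the correlation passes from nearly $0$
to nearly $1$ in a window of width of order $1/n$ around $\be_0$.
Correspondingly, the zero $\tau=i\tan(\pi/2N)$ gives a complex value
of $\be$ which tends to $\be_0$. We will see that real blocks are
rigid enough for this whenever the pure model is ordered. Graphs made
of many long parallel paths were used to produce zeros by Sokal
\cite{So04}. The passage from abrupt dependence to zeros by normal
families is known from the hard-core model \cite{BBGPR}.

To exclude cancellations of Wolff's type, we let $p$ become complex.
If the free energy were analytic at a given temperature for too many
values of $p$, all its Taylor coefficients at $p=0$ would be analytic
in a common neighbourhood of that temperature. These coefficients are
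finite sums, and the first one which involves a zero contains no
cancellation. The continuation step is a case of the cross theorem of
Bernstein and Siciak \cite{Si69}. Exceptional sets of the same kind
appear in P\'erez-Marco's work on divergent normal forms \cite{PM03}.

Section~\ref{sec:model} contains the definitions and the three
theorems. In Section~\ref{sec:clusters} we identify the singularities
with the real limit points of zeros of finite clusters. Such limit
points are produced in Section~\ref{sec:weak} and excluded at high
temperatures in Section~\ref{sec:high}. Section~\ref{sec:small} treats
small concentrations, and Section~\ref{sec:remarks} lists what remains
open. Three auxiliary lemmas are proved in the appendices.

\section{Model and Results}\label{sec:model}

Let $d\geq2$. A \emph{signed graph} is a finite subgraph $G$ of $\Z^d$
with a sign $J_{xy}=\pm1$ on each of its bonds. We write $|G|$ for its
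number of sites. Its \emph{partition function} is
\begin{equation}
 Z_G(\be,h)=\sum_{\si}\exp\Bigl(\be\sum_{\langle x,y\rangle\in G}
 J_{xy}\si_x\si_y+h\sum_{x\in G}\si_x\Bigr),
\end{equation}
where $\si_x=\pm1$, and $\av{\cdot}_G$ is the corresponding Gibbs
expectation. Let $\be_c\in(0,\infty)$ be the critical inverse
temperature of the pure ferromagnet on $\Z^d$.

In the case of \emph{bond dilution}, each bond of $\Z^d$ is occupied
independently with probability $p$. In the case of \emph{site
dilution}, each site is occupied independently with probability $p$,
and we keep all bonds between occupied sites. Everything below applies
to both cases, with $p_c$ the respective percolation threshold. The
signs are independent of each other and of the dilution, with
$\Pro(J_{xy}=-1)=r$. Thus $r=0$ is the dilute ferromagnet, $r=\frac12$
the dilute Edwards-Anderson spin glass, and $r=1$ the dilute
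antiferromagnet.

If $G_\La$ is the resulting signed graph in a cube $\La$, the
\emph{quenched free energy} is, up to the usual factor $-1/\be$,
\begin{equation}
 f(p,\be,h)=\lim_{\La\uparrow\Z^d}\frac1{|\La|}\,
 \Exp\log Z_{G_\La}(\be,h).
\end{equation}
For $p<p_c$ it is infinitely differentiable in $(\be,h)$, as we recall
in Section~\ref{sec:clusters}.

We say that a statement holds for \emph{quasi-every} $p\in(0,p_c)$ if
it holds outside a countable union of compact sets of logarithmic
capacity zero. Such a union has Hausdorff dimension zero, and in
particular Lebesgue measure zero.

\begin{thm}\label{thm:temp}
Let $r\in[0,1]$. For quasi-every $p\in(0,p_c)$, the function
$\be\mapsto f(p,\be,0)$ is analytic on $(0,\be_c)$ and is analytic at
no point of $[\be_c,\infty)$.
\end{thm}

\begin{thm}\label{thm:field}
There is a constant $\be_1=\be_1(d)<\infty$ for which the following
holds.
\begin{enumerate}
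\item Let $r<1$. If $\be\geq\be_c$, then for quasi-every $p\in(0,p_c)$
 the function $h\mapsto f(p,\be,h)$ is not analytic at $0$. If
 $0<\be<\be_c$, it is analytic at $0$ for every $p<p_c$.
\item Let $r>0$ and $\be>\be_1$. For quasi-every $p\in(0,p_c)$, the
 function $h\mapsto f(p,\be,h)$ is analytic at no point with
 $|h|\leq\be-\be_1$.
\item Let $r>0$ and $h\neq0$. For quasi-every $p\in(0,p_c)$, the
 function $\be\mapsto f(p,\be,h)$ is analytic at no point of
 $[\be_1+|h|,\infty)$.
\end{enumerate}
\end{thm}

The singularities of the spin glass thus fill an open region of the
$(\be,h)$-plane. In the ferromagnet, the Lee-Yang theorem excludes a
singularity in the field at any $h\neq0$.

\begin{thm}\label{thm:small}
Let $r<1$. There are $\be_2<\infty$ and $p_0=p_0(d,r)>0$ such that,
for every $\be\geq\be_2$ and every $0<p\leq p_0$,
\begin{equation}
 \bigl|\partial_h^kf(p,\be,0)\bigr|\geq(k-1)!\,
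 \Bigl(\frac{k}{\pi e\log(1/p)}\Bigr)^k
\end{equation}
for all sufficiently large $k\in4\Z$. In particular, the Taylor series
in $h$ has radius of convergence zero.
\end{thm}

Theorems~\ref{thm:temp} and~\ref{thm:field} are proved in two steps.
Proposition~\ref{prop:transfer} reduces them to statements about zeros
of the functions $Z_G$, in which $p$ no longer appears. These
statements are Propositions~\ref{prop:temp}, \ref{prop:field},
and~\ref{prop:high}. The proof of Theorem~\ref{thm:small} does not use
this reduction. Throughout, $c$ and $K$ are positive constants which
may change from line to line.

\section{Cluster Representation}\label{sec:clusters}

A \emph{cluster} is a finite connected signed graph which occurs with
positive probability as a connected component of the diluted lattice
(for the given $r$ and any $p\in(0,1)$). Let $C_0$ be the component of
the origin. For a cluster $C\ni0$,
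\begin{equation}
 W_p(C):=\Pro(C_0=C)=\nu(C)\,p^{n(C)}(1-p)^{b(C)}.
\end{equation}
Here $\nu(C)>0$ is the probability of the signs, while $n(C)$ and
$b(C)$ count the bonds, or sites, which are required to be occupied
and vacant. Note that $n(C)+b(C)\leq(2d+1)|C|$.

For $p<p_c$, the size $|C_0|$ has a finite exponential moment; see
\cite{AB87} and \cite[Section~6.3]{Gr99}. For real $(\be,h)$ in a
compact set we have $|\log Z_C|\leq K|C|$. Since $\log Z$ is additive
over components, dominated convergence gives
\begin{equation}\label{eq:series}
 f(p,\be,h)=\sum_{C\ni0}W_p(C)\,\frac{\log Z_C(\be,h)}{|C|}.
\end{equation}
The derivatives of $\log Z_C$ are cumulants, bounded by powers of
$|C|$. Hence \eqref{eq:series} may be differentiated term by term in
$(\be,h)$ any number of times.

The series also converges absolutely and uniformly for complex $p$
near any $q\in[0,p_c)$. For $q>0$ this follows from
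$|W_p(C)|\leq(1+\de)^{|C|}W_q(C)$, where $\de\to0$ as $p\to q$. For
$q=0$ it follows because at most $K^{n+1}$ clusters $C\ni0$ have
$n(C)=n$. Thus $f$ is holomorphic in $p$ on a complex neighbourhood
$\Omega$ of $[0,p_c)$, and continuous on $\Omega\times\R^2$.

Let $t$ denote one of the variables $\be,h$, the other being fixed at
a real value. We write $f(p,t)$ and $Z_C(t)$. The functions $Z_C$ are
entire, and positive on $\R$. Define
\begin{equation}
 \cS=\R\cap\overline{\{t\in\C:\ Z_C(t)=0\text{ for some cluster }C\}}.
\end{equation}

\begin{prop}\label{prop:transfer}
For every $p<p_c$, the function $f(p,\cdot)$ is analytic on
$\R\setminus\cS$. For quasi-every $p\in(0,p_c)$, it is analytic at no
point of $\cS$.
\end{prop}

\begin{proof}
If $t_0\notin\cS$, all the functions $\log Z_C$ are holomorphic in a
common disc around $t_0$. Their real parts are at most $K|C|$ there,
and $|\log Z_C(t_0)|\leq K|C|$. By the Borel-Carath\'eodory
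inequality, $|\log Z_C|/|C|$ is uniformly bounded in the disc of half
the radius. The first claim follows from \eqref{eq:series}.

The set of points where a function is not analytic is closed, and
$\cS$ has a countable dense subset. It therefore suffices to prove the
second claim for a single $t_0\in\cS$. For integers $k,l\geq1$ and
$m\geq0$, put
\begin{gather}
 c_{k,m}(p)=\int_0^\pi f\bigl(p,t_0+k^{-1}\cos\theta\bigr)
 \cos m\theta\,d\theta,\\
 E_{k,l}=\bigl\{p\in[l^{-1},p_c-l^{-1}]:\
 |c_{k,m}(p)|\leq le^{-m/l}\text{ for all }m\bigr\}.
\end{gather}
These are the Chebyshev coefficients of $f(p,\cdot)$ on
$I_k=[t_0-k^{-1},t_0+k^{-1}]$, and the sets $E_{k,l}$ are compact. We
recall Bernstein's theorem. A function analytic near $I_k$ has
exponentially decaying coefficients. Conversely, a continuous function
with coefficients $O(e^{-am})$ extends holomorphically to an open
ellipse around $I_k$ which depends only on $I_k$ and $a>0$. In
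particular, every $p\in(0,p_c)$ for which $f(p,\cdot)$ is analytic at
$t_0$ lies in some $E_{k,l}$. We suppose that $E=E_{k,l}$ has positive
capacity and derive a contradiction.

Let $D$ be the open $2\de$-neighbourhood of $[0,p_c-l^{-1}]$ in $\C$,
with $\de<l^{-1}$ so small that $\overline D\subset\Omega$. The
functions $c_{k,m}$ are holomorphic in $\Omega$ and bounded on
$\overline D$, uniformly in $m$. The domain $D\setminus E$ is
connected. The harmonic measure of $E$ in this domain is positive,
because $E$ has positive capacity, so it is at least some $\omega>0$
on the circle $|p|=\de$. The two-constants theorem
\cite[Section~4.3]{Ra95} gives
\begin{equation}\label{eq:twoconst}
 |c_{k,m}(p)|\leq Ke^{-\omega m/l},\qquad|p|=\de .
\end{equation}
Write $f(p,t)=\sum_{n\geq0}f_n(t)p^n$ for $|p|\leq\de$ and real $t$.
By \eqref{eq:twoconst} and Cauchy's inequality, the $m$-th Chebyshev
coefficient of $f_n$ has modulus at most $K\de^{-n}e^{-\omega m/l}$.
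Consequently, all the $f_n$ extend holomorphically to one and the same
ellipse $U\ni t_0$.

Since $t_0\in\cS$, there are clusters $C\ni0$ for which $Z_C$ has a
zero in $U$. Choose one with the smallest value $n$ of $n(C)$, and let
$z\in U$ be such a zero. Expanding \eqref{eq:series} in $p$, we get
\begin{equation}\label{eq:fn}
 f_n'(t)=\sum_{n(C)=n}\frac{\nu(C)}{|C|}\,\frac{Z_C'(t)}{Z_C(t)}
 +\sum_{n(C)<n}a_{n,C}\,\frac{Z_C'(t)}{Z_C(t)},\qquad t\in I_k,
\end{equation}
where both sums are finite and the $a_{n,C}$ are constants. The
right-hand side is meromorphic in $U$, so the identity extends to $U$.
By minimality, the second sum has no pole in $U$. In the first sum all
residues at $z$ are non-negative, and at least one is positive. Hence
$f_n'$ has a pole at $z$, which is the desired contradiction.
\end{proof}

\section{Weak Boundary Bonds}\label{sec:weak}

We now construct points of $\cS$. All graphs in this section are
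connected induced subgraphs of $\Z^d$, so they are clusters for both
kinds of dilution once the signs are admissible.

Attaching a short path to a cluster multiplies its partition function
by an affine function of a spin expectation. If there are no zeros,
this expectation must omit a certain value. With two different paths
we can apply the following lemma; compare \cite{BBGPR}.

\begin{lem}\label{lem:normal}
Let $a_1,a_2$ be holomorphic in a disc $U$ centred at $t_0$, with
$a_1(t_0)\neq a_2(t_0)$. Consider all holomorphic functions $g$ on $U$
such that $|g(t_0)|\leq1$ and $g(t)\notin\{a_1(t),a_2(t)\}$ for every
$t\in U$. This family is equicontinuous at $t_0$.
\end{lem}

\begin{proof}
Shrink $U$ so that $a_1\neq a_2$ throughout. The functions
$(g-a_1)/(a_2-a_1)$ omit $0$ and $1$ and are uniformly bounded at
$t_0$. By Schottky's theorem they are uniformly bounded in a smaller
disc, and Cauchy's inequality applies.
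\end{proof}

For the temperature variable, we need the order in a cube to reach its
free boundary. The next lemma is essentially known; see
Appendix~\ref{app:FK}.

\begin{lem}\label{lem:order}
For $\be>\be_c$ there is $c_0>0$ such that
$\av{\si_x\si_y}_\La\geq c_0$ for all cubes $\La$ and all $x,y\in\La$,
when $J\equiv1$ and $h=0$.
\end{lem}

\begin{prop}\label{prop:temp}
Let $r\in[0,1]$, $h=0$, and $t=\be$. Then $[\be_c,\infty)\subset\cS$.
\end{prop}

\begin{proof}
We take $J\equiv1$. If $r=1$, we use $J\equiv-1$ instead, which gives
the same partition functions at $h=0$ because $\Z^d$ is bipartite. As
$\cS$ is closed, it suffices to consider $\be_0>\be_c$. Suppose that
no $Z_C$ vanishes in a disc $U$ around $\be_0$.

Given $n\geq8$ and $N\geq1$, put $M=n+2N$ and consider the lattice
cubes
\[
 B=[-M,0]\times[0,M]^{d-1},\quad B'=[n,n+M]\times[0,M]^{d-1},\quad
 P=[0,n-6]^d .
\]
Let $G$ consist of $B\cup P$, of $B'$, and of the $N$ straight chains
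from $x_j=(n+2j)e_2\in B$ to $x_j'=x_j+ne_1\in B'$, $1\leq j\leq N$.
The small cube $P$ brings the two blocks within a bounded distance of
each other. We set
\[
 y=(n-6)e_1\in P,\qquad y'=ne_1\in B',\qquad
 g(\be)=\av{\si_y\si_{y'}}_G .
\]

We can join $y$ to $y'$ by a straight path of $6$ bonds. We can also
join them by a path of $8$ bonds, with the successive steps
$e_1,e_1,e_2,e_1,e_1,-e_2,e_1,e_1$. Either operation gives a cluster,
whose partition function is
\begin{equation}
 2^{k-1}\cosh^k\be\;Z_G(\be)\,\bigl(1+g(\be)\tanh^k\be\bigr),
 \qquad k=6,8 .
\end{equation}
Thus, if $U$ is small, $g$ is holomorphic in $U$ and omits
$-\coth^6\be$ and $-\coth^8\be$. By Lemma~\ref{lem:normal}, the
functions $g$ are equicontinuous at $\be_0$, uniformly in $n$ and $N$.

Now let $\be\geq\be_0$ be real. Summing over the inner spins of a
chain replaces it by one bond, which we call a link. The hyperbolic
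tangent of its coupling is $\tau=\tanh^n\be$. In the random-cluster
representation \cite{Gr06}, $g$ is the probability that $y$ is
connected to $y'$. Given all other bonds, a link is open with
probability $\tau$ or $2\tau/(1+\tau)$. A connection requires an open
link, so
\begin{equation}\label{eq:upper}
 0\leq g(\be)\leq2N\tau .
\end{equation}

On the other hand, the random-cluster measure dominates the product of
the free measures on $B\cup P$ and on $B'$ with independent links of
density $\tau$. In this product measure, let $X$ count the indices $j$
for which $x_j$ is connected to $y$ in $B\cup P$ and $x_j'$ to $y'$ in
$B'$. Let $c_0$ be the constant of Lemma~\ref{lem:order} at $\be_0$.
Since $0\in B\cap P$, Griffiths' inequalities show that $X$ has mean
at least $c_0^3N$. As $X\leq N$, we have $X\geq c_0^3N/2$ with
probability at least $c_0^3/2$. Therefore
\begin{equation}\label{eq:lower}
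 g(\be)\geq\tfrac12c_0^3\bigl(1-e^{-c_0^3N\tau/2}\bigr).
\end{equation}

Fix any $\be'>\be_0$, take
$N=\lfloor(\tanh\be_0\tanh\be')^{-n/2}\rfloor$, and let $n\to\infty$.
Then $g(\be_0)\to0$ by \eqref{eq:upper}, whereas
$\liminf g(\be')\geq c_0^3/2$ by \eqref{eq:lower}. Since $\be'$ can be
arbitrarily close to $\be_0$, this contradicts equicontinuity.
\end{proof}

In a field, we use a single antiferromagnetic cube and let weak
boundary fields choose between its two N\'eel states. For a subset $A$
of a cube $\La$, let $\partial A$ be the set of bonds between $A$ and
$\La\setminus A$. The following Peierls estimate, proved in
Appendix~\ref{app:Peierls}, defines the constant $\be_1$.

\begin{lem}\label{lem:Peierls}
There is $\be_1(d)\in(0,\infty)$ with the following property. Consider
the ferromagnet on a cube $\La$, with free boundary conditions and
with fields $h_x$ such that
\begin{equation}\label{eq:balanced}
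 \Bigl|\sum_{x\in A}h_x\Bigr|\leq\eta\,|\partial A|
 \qquad\text{for all }A\subset\La .
\end{equation}
If $\be-\eta\geq\be_1$, then any two spins differ with probability at
most $10^{-3}$.
\end{lem}

\begin{prop}\label{prop:field}
Let $r>0$, $h_0\neq0$, and $\be_0-|h_0|>\be_1$. Let $t$ be either of
the two variables, and let $t_0$ correspond to the point
$(\be_0,h_0)$. Then $t_0\in\cS$.
\end{prop}

\begin{proof}
We take $J\equiv-1$. Since $Z_C$ is even in $h$, we may assume that
$h_0>0$. Suppose that no $Z_C$ vanishes in a disc around $t_0$.

First we describe the boundary fields, for real $\be,h>0$. A chain of
$k$ further sites hanging from a site $x$ contributes a constant
multiple of $e^{u_k\si_x}$, where
\begin{equation}\label{eq:recursion}
 u_0=0,\qquad\tanh u_{k+1}=-\tanh\be\,\tanh(h+u_k).
\end{equation}
The map $u_k\mapsto u_{k+1}$ is a strictly decreasing contraction of
$[-h,0]$, with non-vanishing derivative. Hence $u_1<u_2<0$, and
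$\de_n=(u_n-u_{n+1})/2$ is positive for even $n$. In the variable
$e^{2u}$ this is a M\"obius map. Its multiplier at the fixed point is
the ratio of the eigenvalues
$e^{-\be}\cosh h\pm(e^{-2\be}\sinh^2h+e^{2\be})^{1/2}$ of the transfer
matrix, the one of smaller modulus being the numerator. Therefore,
along even $n$,
\begin{equation}\label{eq:rate}
 \de_n^{1/n}\to\varrho=\frac{\Delta-1}{\Delta+1},\qquad
 \Delta=\Bigl(1+\frac{e^{4\be}-1}{\cosh^2h}\Bigr)^{1/2}.
\end{equation}
The rate $\varrho$ is strictly increasing in $\be$ and strictly
decreasing in $h$.

Let $n$ be even, let $\La=[1,6N]^d$, and put $z_j=(6N,3j-1,1,\dots,1)$
for $1\leq j\leq2N$. The cluster $G$ is obtained from $\La$ by
attaching to each $z_j$ a straight chain in the direction $e_1$. This
chain has $n$ sites if $j$ is even and $n+1$ sites if $j$ is odd. Let
$y=(1,\dots,1)$ and $g(t)=\av{\si_y}_G$. Attaching a chain of $k=1,2$
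sites to $y$, in the direction $-e_1$, gives another cluster. Its
partition function contains the factor $1+g\tanh u_k$. So $g$ omits
$-\coth u_1$ and $-\coth u_2$, which are holomorphic and distinct near
$t_0$. By Lemma~\ref{lem:normal}, the functions $g$ are equicontinuous
at $t_0$, uniformly in $n$ and $N$.

Now let $t$ be real, with $h>0$ and $\be-h>\be_1$. Put
$\xi_x=s_x\si_x$, where $s_x=\pm1$ is the parity of $x$, normalized by
$s_{z_j}=(-1)^j$. After summing over the chains, $\xi$ is a
ferromagnet on $\La$ with fields $s_xh$. At each $z_j$ there is the
additional field $(-1)^j\bar u+\de_n$, where $\bar u=(u_n+u_{n+1})/2$.
Let $\mu$ be the measure obtained by omitting $\de_n$. Then
\begin{equation}
 s_y\,g(t)=m(2N\de_n),\qquad
 m(\kappa)=\frac{\mu(\xi_ye^{\kappa S})}{\mu(e^{\kappa S})},\qquad
 S=\frac1{2N}\sum_{j=1}^{2N}\xi_{z_j}.
\end{equation}

Cover $\La$ by dimers parallel to $e_1$, and join $z_{2i-1}$ to
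$z_{2i}$ by a segment parallel to $e_2$. This groups the fields of
$\mu$ into opposite pairs of modulus at most $h$, joined by
bond-disjoint paths. Thus \eqref{eq:balanced} holds with $\eta=h$, and
Lemma~\ref{lem:Peierls} gives
\begin{equation}
 \mu(|\xi_y-S|)\leq0.002,\qquad\mu(S^2)\geq0.998 .
\end{equation}
The reflection $x_2\mapsto6N+1-x_2$ reverses parities and sends $z_j$
to $z_{2N+1-j}$. Combined with the spin flip, it preserves $\mu$, so
$S$ has a symmetric law. It follows that $|m(0)|\leq0.002$. Using
$S\sinh S\geq S^2$, we also get
\begin{equation}
 m(1)\geq\frac{\mu(S\sinh S)-0.002\,e}{\mu(\cosh S)}
 \geq\frac{0.99}{\cosh1}>\frac12 .
\end{equation}
Finally, $m'(\kappa)$ is a covariance of $\xi_y$ and $S$. It lies in
$[0,1]$ by the FKG inequality.

Choose a real $t'$, arbitrarily close to $t_0$, with
$\varrho(t')>\varrho(t_0)$. Take
$N=\lfloor(\varrho(t_0)\varrho(t'))^{-n/2}\rfloor$ and let
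$n\to\infty$. By \eqref{eq:rate}, $2N\de_n$ tends to $0$ at $t_0$ and
to $\infty$ at $t'$. Hence $\limsup|g(t_0)|\leq0.002$ and
$\liminf|g(t')|\geq\frac12$, contradicting equicontinuity.
\end{proof}

\section{Absence of Zeros at High Temperatures}\label{sec:high}

\begin{prop}\label{prop:high}
If $0<\be_0<\be_c$, there is a neighbourhood of $(\be_0,0)$ in $\C^2$
in which $Z_G\neq0$ for all signed graphs $G$.
\end{prop}

For the pure ferromagnet, analyticity up to $\be_c$ is due to Ott
\cite{Ott20}. We need uniformity in the graph and in the signs, and
use an induction in the spirit of \cite{DS87}.

Let $v=e^{2\be}-1$ and $\Xi_G=e^{\be|E(G)|}Z_G$, where $E(G)$ is the
set of bonds of $G$. Writing
$e^{\be(J\si\si'+1)}=1+v\mathbf 1_{\{J\si\si'=1\}}$ and expanding, we
get
\begin{equation}\label{eq:FK}
 \Xi_G=\sum_{\omega\subset E(G)}\ \prod_Yw(Y),
\end{equation}
where $Y$ runs over the components of $\omega$, including isolated
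sites. The weight $w(Y)$ is zero unless some spin configuration
satisfies all bonds of $Y$. In that case
$w(Y)=2v^{|E(Y)|}\cosh(hM_Y)$, where $M_Y$ is the total spin of such a
configuration on $Y$.

A superscript $0$ will denote the value at $(\be_0,0)$. At this point,
\eqref{eq:FK} defines a probability measure $\phi_G$. Let $Y_x$ be the
component of $x$. The next lemma is proved in Appendix~\ref{app:FK}.

\begin{lem}\label{lem:mixing}
There are $a\in(0,1]$ and $c,K>0$, depending only on $d$ and $\be_0$,
such that $\phi_G(e^{a|Y_x|})\leq K$ for all $G$ and $x\in G$.
Moreover, if $G$ and $D$ coincide in the cube of radius $L$ around
$x$, then
\begin{equation}
 \bigl|\phi_G(|Y_x|=1)-\phi_D(|Y_x|=1)\bigr|\leq Ke^{-cL}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
We write $G-\Ga$ for the graph obtained by deleting the sites of $\Ga$
and the bonds incident to them. Put $Q_G(x)=\Xi_G/\Xi_{G-x}$, with
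$\Xi_\emptyset=1$. Note that
\begin{equation}\label{eq:Q0}
 2\leq Q_G^0(x)=\frac2{\phi_G(|Y_x|=1)}\leq2e^{4d\be_0}.
\end{equation}
Let $L$ be a large even integer, let $\ve=a/(4(2L+1)^d)$, and let
$\eta>0$. We choose the neighbourhood so small that
\begin{equation}\label{eq:nbhd}
 |w(Y)|\leq e^{\ve|Y|}w^0(Y),\qquad|Q_D(x)-Q_D^0(x)|\leq\eta
\end{equation}
for all $Y$, and for all $D\ni x$ contained in the cube of radius $L$
around $x$. Up to translation there are finitely many such $D$. We
prove, by induction on $|G|$, that
\begin{equation}\label{eq:induction}
 \Xi_G\neq0\quad\text{and}\quad|Q_G(x)-Q_G^0(x)|\leq\ve
 \quad\text{for all }x\in G .
\end{equation}

Fix $x\in G$, and drop it from the notation for $Q$. Let $A$ be the
set of sites of $G$ at $\ell^\infty$-distance exactly $L$ from $x$. We
split \eqref{eq:FK} according to the union $\Ga$ of the components
which meet $A$. Let $w(\Ga)$ be the product of their weights, and put
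\[
 \pi(\Ga)=w(\Ga)\,\frac{\Xi_{G-x-\Ga}}{\Xi_{G-x}} .
\]
Let $D(\Ga)$ be the part of $G-\Ga$ at distance less than $L$ from
$x$. It is disconnected from the rest of $G-\Ga$. Hence
$\Xi_{G-\Ga}=Q_{D(\Ga)}\Xi_{G-x-\Ga}$ whenever $x\notin\Ga$. The same
splitting for $G-x$ shows that $\sum_{\Ga\not\ni x}\pi(\Ga)=1$.
Therefore
\begin{equation}\label{eq:split}
 Q_G-Q_G^0=\sum_{\Ga\not\ni x}\pi(\Ga)\bigl(Q_{D(\Ga)}-Q_G^0\bigr)
 +\sum_{\Ga\ni x}\pi(\Ga).
\end{equation}

The ratio in $\pi(\Ga)$ is a product of at most $|\Ga|$ factors $1/Q$
belonging to smaller graphs. By \eqref{eq:Q0} and the inductive
hypothesis, each has modulus at most $e^\ve/Q^0$. Thus
$|\pi(\Ga)|\leq e^{2\ve|\Ga|}\pi^0(\Ga)$. If $x\notin\Ga$, then
$\pi^0(\Ga)$ is the probability of $\Ga$ under $\phi_{G-x}$. If
$x\in\Ga$, it is $Q_G^0$ times its probability under $\phi_G$.

Since $|\Ga|\leq\sum_{z\in A}|Y_z|$ and $4\ve|A|\leq a$, H\"older's
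inequality and Lemma~\ref{lem:mixing} show that $e^{4\ve|\Ga|}$ has
mean at most $K$ under both measures. Under both, $\Ga$ meets the cube
of radius $L/2$ around $x$ with probability at most $KL^de^{-aL/2}$.
We estimate the contribution of these $\Ga$ to \eqref{eq:split} by the
Cauchy-Schwarz inequality. For all other $\Ga$, Lemma~\ref{lem:mixing}
together with \eqref{eq:Q0} and \eqref{eq:nbhd} gives
$|Q_{D(\Ga)}-Q^0_G|\leq\eta+Ke^{-cL/2}$. Altogether,
\begin{equation}
 |Q_G-Q_G^0|\leq K\bigl(\eta+e^{-cL/2}+L^{d/2}e^{-aL/4}\bigr),
\end{equation}
with $K$ independent of $G$ and $L$. Choosing first $L$ large and then
$\eta$ small makes this at most $\ve$. In particular $Q_G\neq0$, and
\eqref{eq:induction} follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:temp} and~\ref{thm:field}]
In each case we apply Proposition~\ref{prop:transfer}. The statements
of analyticity follow from Proposition~\ref{prop:high}. The rest of
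Theorem~\ref{thm:temp} follows from Proposition~\ref{prop:temp}. Parts
(2) and (3) of Theorem~\ref{thm:field} follow from
Proposition~\ref{prop:field}, since $\cS$ is closed.

It remains to check that $0\in\cS$ when $t=h$, $r<1$, and
$\be\geq\be_c$. Ferromagnetic cubes are then clusters. If
$0\notin\cS$, the bound in the first paragraph of the proof of
Proposition~\ref{prop:transfer} and Vitali's theorem would make the
pure free energy analytic at $h=0$. As it is even, its derivative
would be $O(h)$. But for $\be\geq\be_c$ the magnetization is at least
$ch^{1/3}$ for small $h>0$ \cite{ABF87}.
\end{proof}

\section{Small Concentrations}\label{sec:small}

For small $p$ we can rule out cancellations directly. The zeros of a
frustrated cluster need not lie on the imaginary axis, but those
closest to the origin do.

\begin{lem}\label{lem:axis}
Let $\be$ be real and $|C|=n$. Every zero $z$ of $h\mapsto Z_C(\be,h)$
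with $|\operatorname{Im}z|<\pi/n$ is purely imaginary.
\end{lem}

\begin{proof}
Let $M=\sum_{x\in C}\si_x$, and take expectations at $h=0$. By the
spin-flip symmetry, $Z_C(\be,z)/Z_C(\be,0)=\av{\cosh zM}_C$. This is
positive for real $z$. For $z=u+iv$, its imaginary part is
$\av{\sinh uM\,\sin vM}_C$. If $u\neq0$ and $0<|v|<\pi/n$, every term
with $M\neq0$ is non-zero and has the sign of $uv$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $k$ be a positive multiple of $4$, and put $a=\log(1/p)$. The
function $Z_C(\be,\cdot)$ is even and of exponential type. Hadamard's
factorization gives
\[
 \partial_h^k\log Z_C(\be,0)=-(k-1)!\sum_zz^{-k},
\]
where $z$ runs over the zeros, with multiplicities. The purely
imaginary zeros contribute positive terms to the sum.

If $|C|=n$, then $e^{nh}Z_C$ is a polynomial of degree $n$ in
$e^{2h}$. So each half-open horizontal strip of height $\pi$ contains
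$n$ zeros. For $n=1$ they are all imaginary. For $n\geq2$,
Lemma~\ref{lem:axis} bounds the sum of $|z|^{-k}$ over the other zeros
by
\[
 n\Bigl(\frac n\pi\Bigr)^k
 +2n\sum_{j\geq1}\Bigl(\frac2{(2j-1)\pi}\Bigr)^k
 \leq4n\Bigl(\frac n\pi\Bigr)^k .
\]
Therefore, by \eqref{eq:series}, for any cluster $C\ni0$ with an
imaginary zero $z$,
\begin{equation}\label{eq:dominance}
 -\frac{\partial_h^kf(p,\be,0)}{(k-1)!}
 \geq\frac{W_p(C)}{|C|}\,|z|^{-k}-4\pi^{-k}\,\Exp|C_0|^k .
\end{equation}
We have $\Pro(|C_0|=n)\leq K^np^{n-1}$ with $K=K(d)$. If $p$ is so
small that $Ke^{-0.01a}<1$, it follows that
\begin{equation}\label{eq:offaxis}
 4\pi^{-k}\,\Exp|C_0|^k\leq K_p\,\pi^{-k}\max_{n>0}n^ke^{-0.99an}
 =K_p\Bigl(\frac{k}{0.99\,\pi ea}\Bigr)^k .
\end{equation}

For $C$ we take a square grid with $m\times m$ nodes in a coordinate
plane, in which neighbouring nodes are joined by straight paths of
$10$ bonds, and $J\equiv1$. It has $n=m^2+18m(m-1)$ sites and
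$20m(m-1)\leq1.06\,n$ bonds. Hence $W_p(C)\geq e^{-1.1an}$ if
$p\leq p_0(d,r)$.

The nodes form a planar ferromagnet with coupling
$\tanh^{-1}(\tanh^{10}\be)$. For $\be\geq\be_2$, with $\be_2$ large,
Lemma~\ref{lem:Peierls} and Griffiths' inequalities give
$\av{\si_x\si_y}_C\geq0.998\tanh^{10}\be\geq0.99$ for all $x,y\in C$.
Thus $\av{M^2}_C\geq0.99\,n^2$, and $|M|<0.9\,n$ has probability less
than $0.06$. As $\cos(0.675\pi)<-\frac12$, the function
$v\mapsto\av{\cos vM}_C$ is negative at $v=3\pi/(4n)$. So $Z_C$ has an
imaginary zero with $|z|\leq3\pi/(4n)$.

Choose $m$ such that $n=(1+o(1))k/(1.1a)$ as $k\to\infty$. The first
term in \eqref{eq:dominance} is then at least
\begin{equation}
 \frac{e^{-1.1an}}{n}\Bigl(\frac{4n}{3\pi}\Bigr)^k
 =\Bigl(\frac{4+o(1)}{3.3}\cdot\frac k{\pi ea}\Bigr)^k .
\end{equation}
Since $4/3.3>1/0.99>1$, comparison with \eqref{eq:offaxis} completes
the proof.
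\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

We expect the exceptional sets in Theorems~\ref{thm:temp}
and~\ref{thm:field} to be empty, but we have proved this only in the
situation of Theorem~\ref{thm:small}. In particular, we cannot name a
specific concentration to which Theorem~\ref{thm:temp} applies, nor
estimate the strength of the thermal singularity.

Sections~\ref{sec:weak} and~\ref{sec:high} do not involve $p$. In the
proof of non-analyticity, the assumption $p<p_c$ serves only to
continue $f$ to complex concentrations. To treat $p\geq p_c$ in the
same way, one would need a holomorphic extension to a neighbourhood of
$[0,p]$, locally bounded in $(\be,h)$. We do not know whether it
exists in the paramagnetic part of the percolating regime. The
undiluted spin glass is not covered either.

The discreteness of the couplings is used in \eqref{eq:fn}. If the
non-zero couplings had a density, the finite sums would become
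integrals, and the poles could be smeared out.

\appendix

\section{Proof of Lemmas~\ref{lem:order} and~\ref{lem:mixing}}
\label{app:FK}

Let $\psi_L$ be the wired random-cluster measure of the ferromagnet on
a cube of radius $L$. For $\be<\be_c$, the $\psi_L$-probability that
the centre is connected to the boundary is at most $e^{-cL}$
\cite{DRT19}. This implies that, in the infinite-volume measure, the
size of the component of a site has a finite exponential moment
\cite[Section~5.6]{Gr06}.

\begin{proof}[Proof of Lemma~\ref{lem:order}]
For $d\geq3$ we use Bodineau's slab theorem \cite{Bo05}. If
$\be>\be_c$, there is $\ell$ such that the two-point functions in the
slabs $[0,\ell]\times[0,N]^{d-1}$, with free boundary conditions, are
bounded below by a positive constant, uniformly in $N$ and in the two
sites. Any two sites of a large cube lie in two intersecting slabs of
this shape inside the cube. The claim follows from Griffiths'
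inequalities.

For $d=2$, it suffices to connect $x$ to a central site $o$ with
uniformly positive probability in the free random-cluster measure.
Take a lattice path from $x$ to $o$ which follows the straight
segment. Let $e$ be a bond of the path, at distance $k$ from its
nearer end. The square of radius $ck-K$ around $e$ lies in $\La$ and
contains neither $x$ nor $o$. Let $A_e$ be the event that $e$ is
closed and that its dual bond is joined to the boundary of this square
by a dual open path. If $ck-K<1$, we require only that $e$ be closed.

If $x$ and $o$ are not connected, a dual circuit, possibly through the
outer face, separates them. It crosses the path, so some $A_e$ occurs.
The dual model is subcritical, and hence $A_e$ has probability at most
$\min\{1-c,Ke^{-ck}\}$. These events are decreasing. By the FKG
inequality, the probability that none occurs is bounded below by a
convergent product which does not depend on $\La$ or $x$.
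\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mixing}]
We use Newman's comparison with the ferromagnet \cite{Ne94}. Under
$\phi_G$, given all other bonds, a bond is open with probability
$v/(2+v)$ if its ends are not otherwise connected. If they are, this
probability is $v/(1+v)$ or $0$. For the ferromagnet the values are
$v/(2+v)$ and $v/(1+v)$. By Holley's argument, $\phi_G$ restricted to
a cube is dominated by the wired ferromagnetic measure on that cube.
The same holds after conditioning the two measures on ordered
configurations of any set of bonds. The first claim follows.

For the second, we couple $\phi_G$, $\phi_D$, and $\psi_L$ on the cube
around $x$. Reveal, one at a time, the bonds adjacent to the part of
the $\psi_L$-configuration already known to be connected to the
boundary. Use the same uniform variable for the three measures at each
step, so that the first two configurations stay below the third. When
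the exploration stops, the sites not reached are cut off by bonds
which are closed in all three. On these sites, the conditional laws of
$\phi_G$ and $\phi_D$ are both the measure $\phi$ of the same signed
subgraph. Thus the two probabilities differ by at most the
$\psi_L$-probability that $x$ is connected to the boundary.
\end{proof}

\section{Proof of Lemma~\ref{lem:Peierls}}\label{app:Peierls}

Suppose that $\si_x\neq\si_y$. Remove from $\La$ the connected
component of constant sign containing $x$, and let $A$ be the
component of $y$ in the remainder. Then $A$ and $\La\setminus A$ are
connected, and the spins disagree across every bond of $\partial A$.
By \eqref{eq:balanced}, flipping the spins in $A$ multiplies the
weight by at least $e^{2(\be-\eta)|\partial A|}$. So a given set $A$
occurs with probability at most $e^{-2(\be-\eta)|\partial A|}$.

The cycle space of $\La$ is generated by unit squares. Hence
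$\partial A$ is connected, if two bonds of a common unit square are
regarded as adjacent \cite{Ti13}. Let $|\partial A|=k$. By the
isoperimetric inequality in the cube, one of the sets $A$ and
$\La\setminus A$ has at most $Kk^2$ sites. So $\partial A$ contains a
bond within distance $Kk^2$ of $x$ or $y$. It follows that there are
at most $K^k$ possible sets $A$, with $K=K(d)$. The probability that
$\si_x\neq\si_y$ is therefore at most
$\sum_{k\geq1}K^ke^{-2(\be-\eta)k}$, which is at most $10^{-3}$ if
$\be-\eta\geq\be_1(d)$. \qed

\end{document}
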